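# The singular spectrum of polynomials in free random variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among all tracial joint distributions with given marginals, free independence minimizes the singular part of the law of every selfadjoint matrix polynomial. This yields an exact formula for the singular continuous part of any such polynomial in bounded free variables. In particular, polynomials never create singular continuous spectrum, and a scalar selfadjoint polynomial involving at least two atomless free variables always has a density. We also prove that every nonconstant scalar selfadjoint polynomial in a tuple of finite free Fisher information has a density.

## 1. Introduction

Write $\mu=\mu^{ac}+\mu^{sc}+\mu^{pp}$ for the Lebesgue decomposition of a measure on $\mathbb R$, and put $\mu^s=\mu^{sc}+\mu^{pp}$. All random variables are bounded, and all von Neumann algebras carry a faithful normal tracial state $\tau$. The law $\mu_X$ of a selfadjoint matrix $X$ over such an algebra is taken with respect to the normalized trace.

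### Previous results

For a sum of two free variables, the Lebesgue decomposition is known. Bercovici and Voiculescu [8] found the atoms. Belinschi [4] proved, using the Julia–Carathéodory theorem, that there is no singular continuous part unless one summand is constant. Ji [13] proved the analogue for products of positive variables.

Linearization turns an arbitrary polynomial in free variables into a matrix-valued free sum [7], so it is natural to seek the same theory for all polynomials. Belinschi's noncommutative Julia–Wolff–Carathéodory theorem [5] provides boundary theory in this setting. The strongest results I know of are the following.

* **Atoms.** Nonconstant scalar polynomials in atomless free variables have no atoms (Shlyakhtenko–Skoufranis [18]). Belinschi, Bercovici and Liu [6] used [5] to describe the atoms of operator-valued free convolutions. Arizmendi, Cébron, Speicher and Yin [2] proved that free variables produce exactly the atoms that are unavoidable given the marginals. They describe questions about densities as "out of reach".
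* **Algebraic marginals.** Polynomials in free variables with algebraic Cauchy transforms have algebraic Cauchy transforms, and hence no singular continuous part ([18] for semicircular variables, Anderson [1] in general).
* **Finite free Fisher information.** Here nonconstant scalar polynomials have no atoms (Charlesworth–Shlyakhtenko [10], Mai–Speicher–Weber [15]) and have Hölder continuous distribution functions (Banna–Mai [3]). Under a stronger hypothesis, their laws are not purely singular [10].

These results leave open the singular continuous part of a general polynomial, even for free variables with smooth densities. We determine it.

### New results

Let $A_1,\dots,A_d$ be tracial von Neumann algebras with a common finite-dimensional unital subalgebra $(B,\tau)$. A *coupling* is a tracial von Neumann algebra $N$ with unital trace-preserving embeddings $A_j\to N$ that agree on $B$. One coupling is the free product $M=A_1*_B\cdots*_BA_d$. Let $\mathcal A$ be the algebraic free product over $B$. Its elements can be evaluated in every coupling.

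**Theorem A.** *Let $P=P^*\in M_m(\mathcal A)$. Let $X$ be its value in the free product and $Y$ its value in any coupling. Then*
$$\mu_X^{s}\le\mu_Y .$$

Thus $\mu_X^s$ is the largest singular measure that is present in every coupling. The atomic part of this statement is in the line of [2, 6]. The main new content is the singular continuous part.

Now let $x_1,\dots,x_d$ be free selfadjoint variables with laws $\mu_1,\dots,\mu_d$, and let $P$ be a selfadjoint $m\times m$ matrix of noncommutative polynomials. A *$j$-test polynomial* is a polynomial
$$\det\big(t-P(y_1,\dots,\lambda\oplus y_j',\dots,y_d)\big)\in\mathbb C[\lambda,t].$$
Here $k\ge1$ is arbitrary, and $y_i\in M_k(\mathbb C)$ $(i\ne j)$ and $y_j'\in M_{k-1}(\mathbb C)$ are Hermitian, with spectra in $\operatorname{supp}\mu_i$ and $\operatorname{supp}\mu_j$ respectively.

Let $f_j(\lambda,t)$ be the greatest common divisor of all $j$-test polynomials, with the factors independent of $\lambda$ removed, normalized to be monic in $t$. For real $\lambda$ it has at most $m$ roots, all real. Write $Z(f)$ for the measure counting the roots of $f$ with multiplicity.

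**Theorem B.** *For all compactly supported $\mu_1,\dots,\mu_d$,*
$$\mu^{sc}_{P(x)}=\frac1m\sum_{j=1}^d\int Z\big(f_j(\lambda,\cdot)\big)\,d\mu_j^{sc}(\lambda).$$

**Corollary C.**

1. *If no $\mu_j$ has a singular continuous part, then neither does $\mu_{P(x)}$.*
2. *Let $p$ be a scalar selfadjoint polynomial involving at least two of the variables. If every $\mu_j$ has infinite support, then $\mu_{p(x)}^{sc}=0$. If every $\mu_j$ is atomless, then $\mu_{p(x)}$ is absolutely continuous, even when the $\mu_j$ are singular.*

Some hypothesis on the supports is needed in (2): if $x_2^2=1$, then $x_2x_1x_2$ has law $\mu_1$. For $x_1+x_2$, the tests with $k=1$ already recover the absence of singular continuous spectrum in [4], for compact supports.

**Corollary D.** *If $G$ is a free product of virtually abelian groups, then no selfadjoint matrix over $\mathbb CG$ has singular continuous spectrum in the regular representation.*

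The last theorem does not assume freeness. Following [20], call $\xi_1,\dots,\xi_d\in L^1$ *conjugate variables* for a selfadjoint tuple $x$ if $\tau(\xi_jq(x))=(\tau\otimes\tau)(\partial_jq(x))$ for all polynomials $q$, where $\partial_j$ is the free difference quotient. Finite free Fisher information means that they exist in $L^2$.

**Theorem E.** *For every selfadjoint matrix polynomial $P$ there is a finite set $F_P\subset\mathbb R$ that carries $\mu_{P(x)}^s$ whenever $x$ has conjugate variables in $L^1$. If $x$ has finite free Fisher information, then every nonconstant scalar selfadjoint polynomial in $x$ has an absolutely continuous law.*

This applies to $q$-Gaussians for all $-1<q<1$, by [16], and to every bounded solution of the Schwinger–Dyson equations of a polynomial potential.

### Method and quoted tools

To a typical point $t$ of the singular continuous spectrum we attach a finite-dimensional subspace. It is isotropic for a boundary form, and it has index zero. We show that all these subspaces lie in one semialgebraic family. A rank count along that family transfers spectral mass to any coupling.

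We use the following known results.

**(T1) Subordination** ([21]; see [6, §3]). Let $L_1,L_2$ be selfadjoint and free over a subalgebra $\mathcal B$ of a tracial von Neumann algebra. For $b\in\mathcal B$ with $\Im b>0$, there is $\omega\in\mathcal B$ with $\Im\omega>0$ such that
$$E_{W^*(\mathcal B,L_1)}\big[(b-L_1-L_2)^{-1}\big]=(\omega-L_1)^{-1}.$$

**(T2) Poltoratski's theorem** [17, 12]. Put $g_\nu(z)=\int(z-s)^{-1}d\nu(s)$. If $\mu$ is a finite positive measure and $f\in L^1(\mu)$, then $g_{f\mu}(t+iy)/g_\mu(t+iy)\to f(t)$ as $y\downarrow0$, for $\mu^s$-a.e. $t$. Classically, also $|g_\mu(t+iy)|\to\infty$ for $\mu^s$-a.e. $t$.

**(T3) Semialgebraic geometry** [9]. Sets defined from semialgebraic sets by first-order formulas are semialgebraic. A semialgebraic function on $\mathbb R$ is smooth off a finite set. A semialgebraic set is a finite union of smooth semialgebraic manifolds, and a polynomial has finitely many critical values on each of them.

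We also use asymptotic freeness of independently Haar-conjugated matrices [19].

## 2. Linearization and an index

### Reductions

Replacing $A_j$ and $B$ by matrix algebras over them, we may take $m=1$ in Theorem A.

It also suffices to treat $d=2$. Given a coupling $N$, let $N_k\subset N$ be generated by $A_1,\dots,A_k$, and put
$$N^{(k)}=N_k*_BA_{k+1}*_B\cdots*_BA_d.$$
Then $N^{(k)}$ is the free product over $B$ of $A_{k+1}$ and $N_k*_BA_{k+2}*_B\cdots*_BA_d$, while $N^{(k+1)}$ is a coupling of these same two algebras. By the case $d=2$, the singular part of the law of $P$ in $N^{(k)}$ is nondecreasing in $k$. Finally, $N^{(1)}=M$ and $N^{(d)}\subset N$.

So in Sections 2–5 we have $m=1$ and $d=2$. We write $\mu=\mu_X$.

On matrices over a tracial algebra, $\operatorname{Tr}$ is the unnormalized matrix trace tensored with $\tau$, and $\|a\|_2^2=\operatorname{Tr}(a^*a)$. The rank $\operatorname{rk}a$ is the common trace of the left and right supports of $a$. Conditional expectations preserve the trace and act entrywise, and $E$ denotes the one onto $B$.

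### Linearization

We use the standard construction (see [7]). A word in $A_1\cup A_2$ is the upper right entry of $(1-S)^{-1}$, where $S$ has the letters on its superdiagonal. Taking direct sums gives $P/2=\alpha^*(1-S)^{-1}\beta$, with scalar columns $\alpha,\beta$ and $S$ strictly upper triangular. Put
$$c=\binom\beta\alpha,\qquad \Theta=-\begin{pmatrix}0&1-S\\1-S^*&0\end{pmatrix},\qquad L=\begin{pmatrix}0&c^*\\c&\Theta\end{pmatrix}.$$
Then $\Theta$ is invertible over $\mathcal A$, $P=-c^*\Theta^{-1}c$, and $L=L_1+L_2$ with $L_j=L_j^*\in M_n(A_j)$.

Let $e_1$ be the first basis column, and put $e=e_1e_1^*$, $u=\binom1{-\Theta^{-1}c}$ and $C=0\oplus\Theta^{-1}$. Direct multiplication gives
$$(L-ze)u=e_1(P-z),\qquad 1=ue_1^*+C(L-ze).\tag{1}$$
Hence, in every coupling and for nonreal $z$,
$$(ze-L)^{-1}=u(z-P)^{-1}u^*-C.\tag{2}$$

We now double the size. Define
$$T_1(z)=T_1=(L_1,\,-1),\qquad T_2(z)=(L_2-ze,\;1),$$
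$$\Xi=\binom u{L_1u},\qquad \iota=(e_1^*,\,0),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
The $T_j$ are $n\times2n$ matrices over $A_j$, $\Xi$ is a column and $\iota$ is a row. From (1) we obtain
$$T_1\Xi=0,\qquad T_2(z)\Xi=e_1(P-z),\qquad\iota\Xi=1,\tag{3}$$
$$(P-z)\iota=u^*\big(T_1+T_2(z)\big),\qquad 1-\Xi\iota=\binom1{L_1}C\big(T_1+T_2(z)\big)-\binom01T_1.\tag{4}$$
These identities hold over $\mathcal A$. In any coupling they imply
$$\ker T_1\cap\ker T_2(z)=\Xi\ker(Y-z).$$
The projection onto this space has trace $\mu_Y(\{z\})$.

### The index

Write $\mathbf B,\mathbf A_j,\mathbf M$ for the $2n\times2n$ matrices over $B,A_j,M$. For a projection $Q\in\mathbf B$ and $z\in\mathbb C$, let $k_j(z,Q)\in\mathbf A_j$ be the projection onto $\operatorname{ran}Q\cap\ker T_j(z)$. Put
$$\chi(z,Q)=\operatorname{Tr}k_1(z,Q)+\operatorname{Tr}k_2(z,Q)-\operatorname{Tr}Q .$$
This number does not depend on the coupling. Call $Q$ *critical at $z$* if $\chi(z,Q)\ge0$, and *isotropic* if $QJQ=0$.

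For example, take $X=x_1+x_2$, for which one can use $n=1$ and $L_j=x_j$. The line through $(1,a)$, with $a\in\mathbb R$, is isotropic. Its index at $t$ is $\mu_1(\{a\})+\mu_2(\{t-a\})-1$, the quantity familiar from [4, 8].

**Lemma 2.1.** *In every coupling:*

1. *$\chi(z,Q)\le\mu_Y(\{z\})$.*
2. *If $z$ is not an eigenvalue of $Y$ and $Q$ is critical at $z$, then $k_1(z,Q)\vee k_2(z,Q)=Q$.*
3. *If $z$ is not an eigenvalue of $Y$, then any supremum of projections critical at $z$ is critical at $z$.*

*Proof.* The parallelogram law for projections gives
$$\chi(z,Q)=\operatorname{Tr}(k_1\wedge k_2)-\operatorname{Tr}(Q-k_1\vee k_2),$$
and $\operatorname{Tr}(k_1\wedge k_2)\le\mu_Y(\{z\})$. This proves the first two claims.

Suppressing $z$, we have $k_j(Q\vee Q')\ge k_j(Q)\vee k_j(Q')$ and $k_j(Q\wedge Q')=k_j(Q)\wedge k_j(Q')$. Therefore
$$\chi(Q\vee Q')+\chi(Q\wedge Q')\ge\chi(Q)+\chi(Q').$$
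Since $\chi(Q\wedge Q')\le0$ and $\mathbf B$ is finite-dimensional, the third claim follows. ∎

## 3. Spectrum produces critical projections

The next lemma is a quantitative form of the Fredholm module argument in Linnell's proof of the Atiyah conjecture for free groups [14]. Negative powers of a positive element of $\mathbf B$ are taken on its support.

**Lemma 3.1.** *Let $\xi\in\mathbf M$ satisfy $E(\xi\xi^*)\le1$, and let $l_j\in\mathbf A_j$ be projections. Then*
$$\|\xi\|_2^2+\|E\xi\|_2^2\le\sum_{j=1}^2\Big(\operatorname{Tr}l_j+2\sqrt{2n}\,\|(1-l_j)\xi\|_2\Big).$$

*Proof.* By freeness, $L^2(\mathbf M)=\mathbf B\oplus H_1\oplus H_2$, where $H_j$ is the closed span of the reduced words beginning in $\mathbf A_j\ominus\mathbf B$. Let $\xi_j$ be the projection of $\xi$ onto $H_j^\perp$. The left side of the inequality equals $\|\xi_1\|_2^2+\|\xi_2\|_2^2$.

Fix $j$ and put $h=E(\xi_j\xi_j^*)$. Since $H_j$ is a left $\mathbf B$-module, $E(\xi\xi_j^*)=h\le1$. The vector $\zeta=h^{-1/2}\xi_j$ lies in $H_j^\perp$ and satisfies $E(\zeta\zeta^*)\le1$.

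Let $l\in\mathbf A_j$ be the left support of $h^{1/2}l_j$. Since $(l-El)\zeta\in H_j$,
$$\|l\zeta\|_2^2=\operatorname{Tr}\big(E(l)E(\zeta\zeta^*)\big)\le\operatorname{Tr}l\le\operatorname{Tr}l_j .$$
Also $\|h^{1/2}\xi\|_2^2\le\operatorname{Tr}h$ and $\|\zeta\|_2^2\le2n$. Hence
$$\begin{aligned}\operatorname{Tr}h=\langle h^{1/2}\xi,\zeta\rangle&=\langle h^{1/2}\xi,l\zeta\rangle+\langle(1-l)h^{1/2}(1-l_j)\xi,\zeta\rangle\\&\le\tfrac12(\operatorname{Tr}h+\operatorname{Tr}l_j)+\sqrt{2n}\,\|(1-l_j)\xi\|_2 .\end{aligned}$$
As $\operatorname{Tr}h=\|\xi_j\|_2^2$, summing over $j$ proves the lemma. ∎

**Proposition 3.2.** *In every coupling, $\mu(\{t\})\le\mu_Y(\{t\})$ for all real $t$.*

*Proof.* Let $k\in\mathbf M$ be the projection onto $\ker T_1\cap\ker T_2(t)$, and let $Q$ be the support of $E(k)$. Then $k\le Q$, so $k\le k_j(t,Q)$.

Put $b=E(k)^{-1/2}$. Apply Lemma 3.1 to $\xi=bk$, with $l_j$ the left support of $b\,k_j(t,Q)$. Here $l_j\xi=\xi$, $E(\xi\xi^*)=Q$ and $\|E\xi\|_2^2=\operatorname{Tr}k=\mu(\{t\})$. We obtain $\mu(\{t\})\le\chi(t,Q)$, and Lemma 2.1 finishes the proof. ∎

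Define a bounded measurable function $D:\mathbb R\to\mathbf B_+$ by
$$E\big(\Xi\,1_\Delta(X)\,\Xi^*\big)=\int_\Delta D\,d\mu\qquad(\Delta\subset\mathbb R\text{ Borel}).$$
Let $Q_t$ be the support of $D(t)$.

**Proposition 3.3.** *For $\mu$-a.e. $t$, the projection $Q_t$ is critical at $t$.*

*Proof.* Put $\Delta_r=(t-r,t+r)$ and $\eta_r=\mu(\Delta_r)^{-1/2}\,\Xi\,1_{\Delta_r}(X)$. Add zero columns to regard $\eta_r$ as an element of $\mathbf M$. By differentiation of measures, $E(\eta_r\eta_r^*)\to D(t)$ as $r\downarrow0$, for $\mu$-a.e. $t$. Fix such a $t$. Then $\|(1-Q_t)\eta_r\|_2\to0$, and $\|T_j(t)\eta_r\|_2\le r$ by (3).

For $\varepsilon>0$, let $k_j^\varepsilon$ be the spectral projection of $T_j(t)^*T_j(t)+1-Q_t$ for $[0,\varepsilon]$. The two estimates above give $\|(1-k_j^\varepsilon)\eta_r\|_2\to0$.

Put $b=D(t)^{-1/2}$ and $\xi_r=b\eta_r$, and let $l_j$ be the left support of $bk_j^\varepsilon$. Then $E(\xi_r\xi_r^*)\to Q_t$ and $\|(1-l_j)\xi_r\|_2\to0$. After multiplying $\xi_r$ by scalars tending to $1$, we can apply Lemma 3.1. In the limit,
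$$\operatorname{Tr}Q_t\le\operatorname{Tr}k_1^\varepsilon+\operatorname{Tr}k_2^\varepsilon .$$
Finally, $k_j^\varepsilon\downarrow k_j(t,Q_t)$ as $\varepsilon\downarrow0$. ∎

## 4. A smooth family carrying the singular continuous spectrum

So far $Q_t$ is only measurable in $t$. To improve this, we show that criticality is an algebraic condition. The use of truncated multiplication operators below is borrowed from the theory of extensions of rank functions [11].

**Lemma 4.1.** *Let $T(\lambda)$ be a matrix over $M$ depending affinely on $\lambda\in\mathbb C^r$. For every $\gamma\ge0$, the set $S=\{\lambda:\operatorname{rk}T(\lambda)\le\gamma\}$ is Zariski closed.*

*Proof.* Let $W$ be an irreducible component of the Zariski closure of $S$. Then $S\cap W$ is Zariski dense in $W$. Let $V_k\subset\mathbb C[W]$ consist of the restrictions of polynomials of degree at most $k$, and let $h_k=\dim V_k$. Since $h_k$ grows at most polynomially, $\liminf h_{k+1}/h_k=1$.

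Multiplication by $T$ sends columns with entries in $V_k\otimes M$ to columns with entries in $V_{k+1}\otimes M$. It is given by a matrix $T^{(k)}$ over $M$. Choose $h_{k+1}$ points $\lambda_i\in S\cap W$ at which joint evaluation is bijective on $V_{k+1}$. Then $T^{(k)}$ factors through $\bigoplus_iT(\lambda_i)$, so
$$\operatorname{rk}T^{(k)}\le h_{k+1}\gamma.$$

Now let $\lambda_0\in W$, with maximal ideal $\mathfrak m\subset\mathbb C[W]$. By Krull's intersection theorem, the filtration $(V_k\cap\mathfrak m^i)_{i\ge0}$ reaches zero. In bases adapted to these filtrations, $T^{(k)}$ is block triangular. Its $i$-th diagonal block is $T(\lambda_0)$ tensored with the injection
$$(V_k\cap\mathfrak m^i)/(V_k\cap\mathfrak m^{i+1})\to(V_{k+1}\cap\mathfrak m^i)/(V_{k+1}\cap\mathfrak m^{i+1}).$$
Therefore $\operatorname{rk}T^{(k)}\ge h_k\operatorname{rk}T(\lambda_0)$. Comparing the two bounds gives $\operatorname{rk}T(\lambda_0)\le\gamma$. ∎

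Identify the projections of the finite-dimensional algebra $\mathbf B$ with their ranges. They form a finite disjoint union $\mathcal G$ of products of complex Grassmannians.

On a standard affine chart, $\operatorname{Tr}Q$ is constant, and there is an idempotent $\tilde Q\in\mathbf B$ with the same range as $Q$ that is affine in the coordinates. The projection $k_j(z,Q)$ is the kernel projection of $\binom{T_j(z)}{1-\tilde Q}$. Lemma 4.1, applied to the direct sum over $j$, shows that
$$\mathcal Z=\{(z,Q):Q\text{ is critical at }z\}$$
is a complex algebraic subset of $\mathbb C\times\mathcal G$.

**Proposition 4.2.** *There are a finite set $F\subset\mathbb R$ and a smooth projection-valued function $R:\mathbb R\setminus F\to\mathbf B$ such that:*

1. *$R(t)$ is critical at $t$ for all but countably many $t$;*
2. *$Q_t\le R(t)$ for $\mu^{sc}$-a.e. $t$.*

*Proof.* **Step 1: $Q_t$ is isotropic for $\mu^s$-a.e. $t$.** For $\Im z>0$, put
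$$\Pi(z)=\binom1{L_1}\Big[(1,0)+(ze-L)^{-1}T_1\Big]\in\mathbf M,\qquad\pi(z)=E\,\Pi(z).$$
The operator $\Pi(z)$ is the identity on $\ker T_1$ and vanishes on $\ker T_2(z)$.

We claim that $\pi(z)$ is idempotent. First replace $ze$ by $ze+i\varepsilon$. By (T1), the expectation becomes
$$V\cdot(\omega,-1),\qquad\text{where}\quad V=E\Big[\binom1{L_1}(\omega-L_1)^{-1}\Big].$$
This is idempotent because $(\omega,-1)V=1$. Letting $\varepsilon\downarrow0$ proves the claim.

By (2) and the identity $u^*T_1=-\Xi^*J$, the function $\Pi(z)$ differs by a constant from $-\Xi(z-X)^{-1}\Xi^*J$. So (T2) gives, for $\mu^s$-a.e. $t$,
$$\frac{\pi(t+iy)}{g_\mu(t+iy)}\to-D(t)J,\qquad|g_\mu(t+iy)|\to\infty\qquad(y\downarrow0).\tag{5}$$
Dividing $\pi^2=\pi$ by $g_\mu^2$ yields $D(t)JD(t)=0$. That is, $Q_tJQ_t=0$.

**Step 2: orthogonality to all isotropic critical projections.** On each irreducible component of $\mathcal Z$, the coordinate $z$ is either constant or an open map, by the open mapping theorem. Let $F_0$ be the finite set of its constant values.

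Suppose that $t\notin F_0$ satisfies (5), and let $Q$ be critical at $t$. By openness there are $y_i\downarrow0$ and projections $Q^{(i)}\to Q$, with $Q^{(i)}$ critical at $z_i=t+iy_i$. By Lemma 2.1(2), the range of $Q^{(i)}$ is the closed span of its intersections with $\ker T_1$ and $\ker T_2(z_i)$. It is therefore invariant under $\Pi(z_i)$. Applying $E$ gives
$$(1-Q^{(i)})\,\pi(z_i)\,Q^{(i)}=0.$$
By (5), it follows that $D(t)JQ=QD(t)JQ$. If $Q$ is also isotropic, then
$$(JQ)^*D(t)(JQ)=-QJQ\,D(t)JQ=0.$$
Since $D(t)\ge0$, we conclude that $Q_tJQ=0$.

**Step 3: definition of $R$.** For real $t$, let $\Sigma_t$ be the set of isotropic projections critical at $t$. Put
$$R(t)=\bigvee\{Q\in\Sigma_t: QJQ'=0\text{ for all }Q'\in\Sigma_t\}.$$
Since $\mathcal Z$ is algebraic, (T3) shows that $R$ is semialgebraic, and hence smooth off a finite set $F$. By Lemma 2.1(3), $R(t)$ is critical whenever $t$ is not an eigenvalue of $X$. By Proposition 3.3 and Steps 1 and 2, $Q_t$ is one of the projections in the supremum for $\mu^{sc}$-a.e. $t$. ∎

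## 5. Proof of Theorem A

### Substituting an operator on the right

Let $Y=Y^*\in N$. Let $f$ be a compactly supported, norm-smooth function on $\mathbb R$ whose values are columns over $N$. Write $f(t)=\int\hat f(r)e^{irt}dr$, and define
$$[f]_Y=\int\hat f(r)\,e^{irY}dr .$$
Approximating $Y$ by step functions shows that $[f]_Y$ is the norm limit of the Riemann sums $\sum_if(t_i)1_{\Delta_i}(Y)$. The following rules are immediate.

* For constant $c$, we have $[cf]_Y=c[f]_Y$.
* For smooth scalar $\phi$, we have $[\phi f]_Y=[f]_Y\,\phi(Y)$. Also $[f(t)(Y-t)]_Y=0$.
* If $f$ is supported in an open set $K$, then $[f]_Y=[f]_Y1_K(Y)$.
* $\|[f]_Y\|_2\le\int\|\hat f(r)\|_2\,dr$.

We also need a division property:
$$[f]_Y=0\quad\Longrightarrow\quad f(t)=h(t)(Y-t)\ \text{ for some smooth }h.\tag{6}$$
Indeed, in this case $f(t)=\int\hat f(r)(e^{irt}-e^{irY})\,dr$, so we can take
$$h(t)=-\int ir\hat f(r)\int_0^1e^{ir(\theta Y+(1-\theta)t)}\,d\theta\,dr.$$

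### The setting

Fix a coupling $N$ and an open interval $K$ disjoint from $F$. We shall prove that $\mu^{sc}(K)\le\mu_Y(K)$.

Choose a Borel set $S\subset K$ such that $\mu(S)=\mu^{sc}(K)$ and $Q_t\le R(t)$ on $S$. Put $p=1_S(X)$. For smooth matrix functions $b,b'$ over $M$, compactly supported in $K$, we have
$$\big[\big(bT_j+b'(1-R)\big)\Xi\big]_X\,p=0.\tag{7}$$
For the first summand this follows from (3). For the second, the squared $2$-norm of a Riemann sum is at most
$$\sup\|b'\|^2\sum_{i:\,b'(t_i)\neq0}\int_{\Delta_i\cap S}\operatorname{Tr}\big((1-R(t_i))D(t)\big)\,d\mu(t).$$
This tends to zero, because $R$ is continuous and $(1-R(t))D(t)=0$ on $S$.

Write $k_j(t)=k_j(t,R(t))$. Let $\mathcal F_j$ be the set of smooth compactly supported functions $a:K\to M_{1\times2n}(A_j)$ such that
$$a(t)k_j(t)=0\quad\text{for all but countably many }t.$$
For $a\in\mathcal F_j$, put $v_a=[a\Xi]_X\,p\in M$. The first lemma below bounds the rank of these elements in terms of $Y$. The second shows that they account for all of $p$.

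**Lemma 5.1.** *Every finite column of elements $v_a$, with $a\in\mathcal F_1\cup\mathcal F_2$, has rank at most $\mu_Y(K)$.*

*Proof.* Write the column as $\binom{v_1}{v_2}$, where $v_j=[a_j\Xi]_X\,p$ and the rows of $a_j$ lie in $\mathcal F_j$. Let $q_j$ be the smallest projection with entries in $A_j$ such that $q_jv_j=v_j$. The rank in question is at most $\operatorname{Tr}q_1+\operatorname{Tr}q_2$.

Now evaluate $\Xi$ in $N$, and put $w_j=[a_j\Xi]_Y$. The right support of $w=\binom{q_1w_1}{q_2w_2}$ lies under $1_K(Y)$. So it suffices to show that the left support of $w$ is all of $q_1\oplus q_2$. Suppose that $c_j=c_jq_j$ are rows over $N$ with
$$c_1w_1+c_2w_2=0.$$
We must show that $c_1=c_2=0$.

Put $a=c_1a_1+c_2a_2$. By (6), $a(t)\Xi=h(t)(Y-t)$ with $h$ smooth. Hence
$$a(t)=a(t)(1-\Xi\iota)+h(t)(Y-t)\iota.$$
By (4), it follows that $a=b_1T_1+b_2T_2$ for some smooth rows $b_j$ over $N$. After multiplying by a cutoff function, we may assume that the $b_j$ are compactly supported in $K$.

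Put $r_j=c_ja_j-b_jT_j$, so that $r_1=-r_2$. For all but countably many $t$, the row $r_j(t)$ annihilates $k_j(t)$. It therefore annihilates both $k_1(t)$ and $k_2(t)$. By Lemma 2.1(2), applied in $N$, we have $k_1(t)\vee k_2(t)=R(t)$ for all but countably many $t$. By continuity, $r_jR=0$ on $K$. Thus
$$c_ja_j=b_jT_j+r_j(1-R).$$

Multiply on the left by $c_j^*$, and apply the conditional expectation $E_j:N\to A_j$:
$$E_j(c_j^*c_j)\,a_j=E_j(c_j^*b_j)\,T_j+E_j(c_j^*r_j)(1-R).$$
Every matrix in this identity has entries in $A_j$, so the identity also holds in $M$. There, (7) gives $E_j(c_j^*c_j)v_j=0$. Minimality of $q_j$ implies $E_j(c_j^*c_j)q_j=0$. Since $E_j$ is faithful, $c_j=c_jq_j=0$. ∎

**Lemma 5.2.** *The right supports of the $v_a$, for $a\in\mathcal F_1\cup\mathcal F_2$, have supremum $p$.*

*Proof.* Let $p'\le p$ be the largest projection such that $v_ap'=0$ for all these $a$. Since $v_aX=v_{ta}$, the projection $p'$ commutes with $X$. We show that $p'=0$.

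First we allow coefficients in $M$. We claim that
$$[a\Xi]_X\,p'=0\quad\text{if }a\in C_c^\infty\big(K;M_{1\times2n}(M)\big)\text{ and }a(t)k_j(t)=0\text{ for all }t.\tag{8}$$
The finite sums of maps $x\mapsto yE_{A_j}(y'x)$, with $y,y'\in M$, form a nondegenerate $*$-algebra of operators on $L^2(M)$. By Kaplansky's theorem, it contains a net of contractions $\theta_\alpha$ tending strongly to the identity.

Apply $\theta_\alpha$ entrywise. Each $\theta_\alpha a$ is a left $M$-linear combination of elements of $\mathcal F_j$, so $[(\theta_\alpha a)\Xi]_X\,p'=0$. Moreover,
$$\big\|[(a-\theta_\alpha a)\Xi]_X\big\|_2\le\|\Xi\|\int\|(1-\theta_\alpha)\hat a(r)\|_2\,dr\to0,$$
because $\hat a$ is continuous and rapidly decreasing, and $\theta_\alpha\to1$ uniformly on compact sets. This proves (8).

Next, the definitions of $T_j$ and the selfadjointness of $L_j$ give, for $s,t\in K$,
$$k_1(s)Jk_1(t)=0,\qquad k_2(s)Jk_2(t)=(t-s)\,k_2(s)\,\iota^*\iota\,k_2(t).$$
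The projections in the supremum defining $R(t)$ are pairwise $J$-orthogonal and isotropic, so $R(t)JR(t)=0$. Hence the $\mathbf B$-valued kernels
$$\beta_1(s,t)=\frac{R(s)JR(t)}{t-s},\qquad\beta_2(s,t)=R(s)\,\iota^*\iota\,R(t)-\beta_1(s,t)$$
extend smoothly to $K\times K$. They satisfy
$$k_j(s)\beta_j(s,t)k_j(t)=0\qquad(s\ne t).$$

Fix a real $\phi\in C_c^\infty(K)$, and define smooth column functions
$$\eta_j(s)=\big[\phi(\cdot)\,\beta_j(s,\cdot)\,\Xi\big]_X\,p'.$$
For fixed $s$, the rows of $\phi(\cdot)k_j(s)\beta_j(s,\cdot)$ lie in $\mathcal F_j$. Therefore $k_j(s)\eta_j(s)=0$. So (8) applies to the row function $\phi\,\eta_j^*$. Adding over $j$ gives
$$\big[\phi\,(\eta_1+\eta_2)^*\,\Xi\big]_X\,p'=0.\tag{9}$$

By (7), $[\phi R\Xi]_X\,p'=\Xi\phi(X)p'$. Since $\iota\Xi=1$, we get
$$\eta_1(s)+\eta_2(s)=R(s)\,\iota^*\phi(X)p'.$$
Using the same two facts again, the left side of (9) equals
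$$p'\phi(X)\,\iota\,[\phi R\Xi]_X\,p'=\phi(X)^2p'.$$
Thus $\phi(X)p'=0$ for every such $\phi$. As $p'\le1_K(X)$, we have $p'=0$. ∎

*End of the proof of Theorem A.* The right support of a column is the supremum of the right supports of its entries. Lemmas 5.1 and 5.2 therefore give
$$\mu^{sc}(K)=\tau(p)\le\mu_Y(K).$$
Since $F$ is finite, this inequality extends to all open sets, and then to all Borel sets by outer regularity. Proposition 3.2 gives $\mu^{pp}\le\mu_Y$. The measures $\mu^{sc}$ and $\mu^{pp}$ are mutually singular, so $\mu^s\le\mu_Y$. ∎

## 6. The singular continuous part

We need two elementary facts about real-rooted polynomials that are monic in $t$.

**(R1)** Let the coefficients of $G(w,t)$ be real analytic in $w$ on a connected manifold, and let $\nu$ be an absolutely continuous probability measure on that manifold. Put $G_0=\gcd_wG(w,\cdot)$. Then $\int Z(G(w,\cdot))\,d\nu(w)-Z(G_0)$ is absolutely continuous.

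Indeed, outside a proper analytic subset, the roots of $G/G_0$ are locally analytic functions of $w$. None is constant on an open set, since it would then be a root for every $w$. So each has nonzero gradient almost everywhere.

**(R2)** Let $f\in\mathbb C[\lambda,t]$ be real-rooted for real $\lambda$, with no nonconstant factor independent of $\lambda$. Then the map $\nu\mapsto\int Z(f(\lambda,\cdot))\,d\nu(\lambda)$ preserves both absolute continuity and singular continuity.

Indeed, off a finite set, the roots are locally analytic functions of $\lambda$ with nonzero derivative.

### Proof of Theorem B

Let $\sigma$ be the measure on the right side of the formula. It is singular continuous by (R2).

Take independent random variables $\gamma_{j,i}$, for $1\le j\le d$ and $i\ge1$, where $\gamma_{j,i}$ has law $\mu_j$. For $k\ge2$, take independent Haar unitaries $U_j\in U(k)$, independent of the $\gamma_{j,i}$, and put
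$$y_j=U_j\operatorname{diag}(\gamma_{j,1},\dots,\gamma_{j,k})U_j^*.$$
These random matrices define a coupling of the algebras $L^\infty(\mu_j)$. Let $\nu_k$ be the law of $P(y)$. By Theorem A and asymptotic freeness,
$$\mu_{P(x)}^{sc}\le\nu_k^{sc},\qquad\nu_k\to\mu_{P(x)}\ \text{ weakly}.\tag{10}$$

**Computing $\nu_k^{sc}$.** Call an entry $\gamma_{j,i}$ *generic* if its value is not an atom of $\mu_j$. The *pattern* records which entries are generic, together with the values of the others. For fixed $k$ there are countably many patterns. Given the pattern, the generic entries are independent and atomless.

Fix a pattern, and treat the generic entries as indeterminates $\lambda_{j,i}$. Let $\Phi_k\in\mathbb C[(\lambda_{j,i}),t]$ be the greatest common divisor, monic in $t$, of the polynomials $\det(t-P(y))$ over all $U\in U(k)^d$.

Almost surely, forming this gcd commutes with substituting the values of the generic entries. This follows from Bézout's identity over the field of rational functions in the $\lambda_{j,i}$, because a nonzero polynomial in independent atomless variables is almost surely nonzero. By (R1), the measure $\nu_k-\frac1{mk}\mathbb E\,Z(\Phi_k)$ is therefore absolutely continuous.

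Taking the $U_j$ to be permutation matrices shows that $\Phi_k$ divides
$$\prod_{i=1}^k\det\big(t-P(\gamma_{1,\pi_1(i)},\dots,\gamma_{d,\pi_d(i)})\big)$$
for all permutations $\pi_1,\dots,\pi_d$. Since $k\ge2$, any two distinct entries can be placed in different factors of this product. So each irreducible factor of $\Phi_k$ involves at most one generic entry. Consequently
$$\Phi_k=c_k(t)\prod_{(j,i)\text{ generic}}f_{j,i}^{(k)}(\lambda_{j,i},t),$$
where $f^{(k)}_{j,i}$ is monic of degree at most $m$ in $t$ and has no nonconstant factor independent of $\lambda_{j,i}$.

The factors $c_k$ contribute only atoms. By (R2) and symmetry in $i$,
$$\nu_k^{sc}=\frac1m\sum_j\mathbb E_j\int Z\big(f^{(k)}_{j,1}(\lambda,\cdot)\big)\,d\mu_j^{sc}(\lambda).\tag{11}$$
Here $\mathbb E_j$ averages over patterns conditioned on $\gamma_{j,1}$ being generic. Indices $j$ with $\mu_j$ purely atomic are omitted.

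**The polynomial $f_j$ divides $f^{(k)}_{j,1}$.** Give the other generic entries values in the supports of their laws. After conjugation by $U_j^*$, each characteristic polynomial is then a $j$-test polynomial, so it is divisible by $f_j$. The supports in question are infinite. Hence the remainder on division by $f_j$ vanishes identically.

**Almost surely $f^{(k)}_{j,1}=f_j$ for large $k$.** Block diagonal unitaries show that $f^{(k+1)}_{j,1}$ divides $f^{(k)}_{j,1}$. So this sequence stabilizes, say at $f^\infty$.

Almost surely, every atom of every $\mu_i$ occurs infinitely often among the corresponding entries. So do generic entries, unless $\mu_i$ is purely atomic.

Consider a $j$-test in which the eigenvalues belonging to each purely atomic $\mu_i$ are atoms. For large $k$, we can realize it as a diagonal block of $y$ containing $\lambda_{j,1}$, by choosing $U$ and specializing the other generic entries. The complementary block does not involve $\lambda_{j,1}$. Hence $f^\infty$ divides this test polynomial.

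The atoms of a purely atomic measure are dense in its support, so by continuity $f^\infty$ divides every $j$-test polynomial. Thus $f^\infty=f_j$.

**Conclusion.** By (11), $\nu_k^{sc}\ge\sigma$, and $\nu_k^{sc}\to\sigma$ in total variation. The first part of (10) gives $\mu_{P(x)}^{sc}\le\sigma$. The second gives $\mu_{P(x)}\ge\sigma$. Since $\sigma$ is singular continuous, $\mu^{sc}_{P(x)}=\sigma$. ∎

### Proof of Corollary C

Part (1) is immediate from Theorem B.

For (2), suppose that $f_j\ne1$. Since $m=1$, we have $f_j=t-h(\lambda)$ with $h$ a nonconstant polynomial. All the supports are infinite, so divisibility by $f_j$ extends to tests with arbitrary Hermitian matrices. Thus, for every Hermitian $k\times k$ tuple $y$ and every eigenvalue $\lambda$ of $y_j$, the number $h(\lambda)$ is an eigenvalue of $p(y)$.

For a dense set of $y_j$, these $k$ numbers are distinct. It follows that $\|p(y)\|=\|h(y_j)\|$ for all $y$. For fixed $y_j$, the matrix $p(y)$ is then a bounded polynomial function of the other variables, so it does not depend on them. No nonzero noncommutative polynomial vanishes on all Hermitian tuples. Hence $p$ involves only $x_j$, a contradiction.

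So every $f_j$ equals $1$, and $\mu^{sc}_{p(x)}=0$. For atomless marginals, $p(x)$ has no atoms by [18]. ∎

### Proof of Corollary D

We may assume that $G=G_1*\cdots*G_d$ with each $G_j$ finitely generated. The group von Neumann algebra of $G_1\times\cdots\times G_d$ is a coupling of those of the $G_j$.

This product group has a finite-index subgroup $\mathbb Z^r$. In this coupling, a selfadjoint matrix over $\mathbb CG$ therefore becomes a Hermitian matrix of trigonometric polynomials on $\mathbb T^r$. By (R1), its law has no singular continuous part. Apply Theorem A. ∎

## 7. Proof of Theorem E

Apply the linearization of Section 2, using as letters the variables and the constant $m\times m$ matrices. It gives
$$L=a_0+\sum_{j=1}^da_jx_j$$
with Hermitian scalar matrices $a_j$. It also gives a scalar projection $e$ and polynomial matrices $u,C$, satisfying (2) and
$$u^*eu=1,\qquad(L-ze)u=eu(P-z).$$

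**The exceptional set.** Let $\mathcal V$ be the real algebraic set of pairs $(t,Q)$, with $t\in\mathbb R$ and $Q$ a scalar projection, such that
$$Q(a_0-te)Q=0,\qquad Qa_jQ=0\quad(1\le j\le d).$$
Decompose $\mathcal V$ into finitely many smooth semialgebraic manifolds. Let $F_P$ be the finite set of critical values of the coordinate $t$ on them. This set depends only on $P$. If $(t,Q)\in\mathcal V$ and $t\notin F_P$, there is a smooth curve $s\mapsto(s,Q(s))$ in $\mathcal V$ with $Q(t)=Q$.

**Generalized eigenstates.** Put $X=P(x)$, $\mu=\mu_X$ and $\Delta_r=(t-r,t+r)$. The matrix polynomials of the same size as $L$ form a space of countable dimension. So for $\mu$-a.e. $t$, the limit
$$\psi_t(b)=\lim_{r\downarrow0}\frac{(\operatorname{tr}_m\otimes\tau)\big(u^*bu\,1_{\Delta_r}(X)\big)}{\mu(\Delta_r)}$$
exists for all such $b$. It defines a positive functional satisfying
$$\psi_t(e)=1,\qquad\psi_t\big(b(L-te)\big)=0.\tag{12}$$

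Let $D(t)$ now denote the $\mu$-density of $(\mathrm{id}\otimes\tau)(u1_\Delta(X)u^*)$, and let $Q_t$ be its support. For scalar matrices $b$, we have $\psi_t(b)=m^{-1}\operatorname{Tr}(bD(t))$. In particular $\psi_t(1-Q_t)=0$. By Cauchy–Schwarz, for all matrix polynomials $b$,
$$\psi_t(bQ_t)=\psi_t(Q_tb)=\psi_t(b).\tag{13}$$

**We have $(t,Q_t)\in\mathcal V$ for $\mu^s$-a.e. $t$.** Put $W(z)=(ze-L)^{-1}$ and $G(z)=(\mathrm{id}\otimes\tau)W(z)$. For large $|z|$, formula (2) expands $W(z)$ as a geometrically convergent series of polynomials, to which $\partial_j$ can be applied term by term. The Leibniz rule gives
$$\partial_jW_{\alpha\beta}=\sum_{\gamma,\delta}(a_j)_{\gamma\delta}\,W_{\alpha\gamma}\otimes W_{\delta\beta}.$$
The defining relation of the conjugate variables therefore yields
$$(\mathrm{id}\otimes\tau)\big((1\otimes\xi_j)W(z)\big)=G(z)a_jG(z).\tag{14}$$
By analytic continuation, this holds on the whole upper half-plane.

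By (2), the left side of (14) is a constant plus the Cauchy transform of a finite matrix measure that is absolutely continuous with respect to $\mu$. Divide (14) by $g_\mu(t+iy)^2$ and use (T2). For $\mu^s$-a.e. $t$, the left side tends to $0$ and the right side tends to $D(t)a_jD(t)$. Thus $Q_ta_jQ_t=0$ for $j\ge1$.

It follows that $h=Q_t(L-te)Q_t$ equals the scalar Hermitian matrix $Q_t(a_0-te)Q_t$. By (12) and (13),
$$m^{-1}\operatorname{Tr}\big(h^2D(t)\big)=\psi_t\big(h(L-te)Q_t\big)=0.$$
Since $h=Q_thQ_t$, we get $h=0$. So $(t,Q_t)\in\mathcal V$.

**Conclusion.** Suppose that such a $t$ lies outside $F_P$. Take a curve $Q(s)$ through $Q_t$ as above. As in the Feynman–Hellmann argument, differentiate the identity $Q(s)(L-se)Q(s)=0$ at $s=t$:
$$Q'(t)(L-te)Q_t+Q_t(L-te)Q'(t)=Q_teQ_t .$$
Apply $\psi_t$. By (12) and (13), the first term gives $0$, and so does the second, which is its adjoint. The right side gives $1$. This contradiction shows that $\mu^s$ is carried by $F_P$.

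Finally, under finite free Fisher information, a nonconstant scalar selfadjoint polynomial has no atoms [10, 15]. Its law is therefore absolutely continuous. ∎
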